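\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}

\def\CC{\mathbb{C}}\def\EE{\mathbb{E}}\def\FF{\mathbb{F}}\def\GG{\mathbb{G}}
\def\PP{\mathbb{P}}\def\ZZ{\mathbb{Z}}
\def\cO{\mathcal{O}}\def\cU{\mathcal{U}}
\def\fsl{\mathfrak{sl}}\def\fgl{\mathfrak{gl}}
\def\git{/\hspace{-1mm}/}
\def\bv{\bar v}
\def\eps{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}

\title{On compact moduli spaces of smooth K\"ahler--Einstein Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that K\"ahler--Einstein Fano manifolds can vary in moduli without ever degenerating. In every positive dimension, there exist connected components of K-moduli spaces all of whose points are smooth Fano manifolds. More precisely, every positive dimensional GIT moduli space of trilinear forms is such a component. The manifolds are cut out by bilinear equations in a product of two projective bundles over a Grassmannian. Their K-stability is deduced from the GIT stability of the equations by means of Wronskian estimates.
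\end{abstract}

\maketitle

\section{Introduction}

A complex Fano manifold carries a K\"ahler--Einstein metric exactly when it is K-polystable \cite{cds,tian}. The moduli space of such manifolds is compactified by adding their Gromov--Hausdorff limits \cite{lwx,odaka}. These are possibly singular K-polystable Fano varieties, and the K-polystable varieties of given dimension and degree form a projective scheme, the {\it K-moduli space} \cite{lxz,xu}.

\smallskip
A number of its components have been described, among them those of del Pezzo surfaces \cite{mm,oss}, intersections of two quadrics \cite{ss}, cubic threefolds \cite{liuxu}, divisors of multidegree $(1,1,1,1)$ in $(\PP^1)^4$ \cite{cffk}, and Fano threefolds with one modulus \cite{onedim}. In all these cases, singular varieties appear as soon as there are moduli. This leads to a basic question: {\it must every positive dimensional connected component of the K-moduli space contain a singular variety?} Equivalently, if a K\"ahler--Einstein Fano manifold can be deformed at all among such manifolds, can it be made to degenerate? We are not aware of any earlier answer in the literature, and the purpose of this paper is to give a negative one.

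\smallskip
Denote the moduli space of trilinear forms of format $(d_1,d_2,d_3)$ by
$$Q(d_1,d_2,d_3)=\PP(\CC^{d_1}\otimes\CC^{d_2}\otimes\CC^{d_3})\git SL_{d_1}\times SL_{d_2}\times SL_{d_3}.$$

\noindent {\bf Theorem.} {\it Whenever $Q(d_1,d_2,d_3)$ has positive dimension, it is isomorphic to a connected component of a K-moduli space, such that all the K-semistable varieties lying over this component are smooth Fano manifolds.}

\medskip
For example, $Q(2,d,d)$ is the moduli space of binary forms of degree $d$, of dimension $d-3$. So every positive dimension occurs, starting with $Q(2,4,4)\simeq\PP^1$. Another example is $Q(3,3,3)$, which is the weighted projective plane $\PP(6,9,12)$ by Vinberg's theory \cite{vinberg}. We obtain compact moduli spaces of smooth K\"ahler--Einstein Fano manifolds, as well as non-isotrivial smooth families of K-semistable Fano manifolds over $\PP^1$ (Corollary \ref{consequences}).

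\smallskip
The construction starts from a subspace $K$ of codimension $s$ in the space of $a\times b$ matrices. For matrices $x$ and $z$ of sizes $a\times r$ and $r\times b$, the condition $xz\in K$ defines a linear section of a Segre variety. When $b>(s-1)a$, this section is smooth for {\it every} GIT semistable $K$. It has many other deformations, but these disappear when $\CC^r$ is replaced by the tautological bundle on a Grassmannian $G(r,n)$. The resulting manifolds $X_K$ form a locally complete family. Most of the work goes into the following statement, which is Theorem \ref{kstab}.

\medskip\noindent {\bf Theorem.} {\it Let $n\gg r\gg 0$. If $K$ is GIT semistable, respectively polystable, then $X_K$ is K-semistable, respectively K-polystable.}

\medskip
As for spherical varieties \cite{delcroix} or torus actions of complexity one \cite{is}, we only need to test invariant divisors, thanks to \cite{zhuang}. Here the complexity is large and we do not classify them. We bound orders of vanishing by Wronskians, a device borrowed from Diophantine approximation \cite{roth}. A first Wronskian gives a bound that is sharp for linear degenerations. A second one shows that any departure from linearity improves this bound by a term of order $\sqrt r$, while the error terms stay bounded.

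\smallskip
Our manifolds have Picard number three and admit an action of $PGL_n$. Their dimension is large, and we have not made it explicit. We do not know whether there are similar examples of Picard number one, or with finite automorphism groups.

\smallskip
Section 2 describes the manifolds $X_K$, their isomorphisms and their deformations. Section 3 contains two general lemmas on valuations. We establish K-stability in Section 4, and identify the moduli space in Section 5.

\section{Bilinear sections}

We work over $\CC$. Projective bundles parametrize lines, and $\CC[P]_k$ is the space of forms of degree $k$ on a vector space $P$. We fix vector spaces $A,B$ of dimensions $a,b$, and an integer $s$, such that
\begin{equation}\label{range}
a\ge 2,\qquad s\ge 2,\qquad b>(s-1)a.
\end{equation}
Let $\kappa=ab-s$ and $\GG=G(\kappa,A\otimes B)$. Stability of a point $K\in\GG$ refers to the action of $SL(A)\times SL(B)$.

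\subsection*{Semistable subspaces}
A {\it filtration} of a finite dimensional vector space $M$ is a function $v:M\to\ZZ\cup\{\infty\}$, finite outside the origin, such that the sets $\{v\ge t\}$ are subspaces. Its {\it mean} $\bv(M)$ is the maximum, over all bases of $M$, of the average value of $v$. The maximum is attained on the bases that split the filtration. Two filtrations $v\ge v'$ with the same mean are equal.

Filtrations of $A^\vee$ and $B^\vee$ induce one on their tensor product, hence on its quotient $K^\vee$. By the Hilbert--Mumford criterion, $K$ is semistable if and only if we always have
\begin{equation}\label{HM}
\bv(K^\vee)\ge \bv(A^\vee)+\bv(B^\vee).
\end{equation}
If $K$ is polystable and equality holds, the filtrations can be split by gradings for which $K$ is a graded subspace. Indeed, choose any splitting. The limit of $K$ under the corresponding one-parameter subgroup is semistable, so it lies in the orbit of $K$. By \cite[Theorem 3.3]{bmrt}, applied to the cone over $\GG$, it is conjugate to $K$ by an element preserving the filtrations.

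\begin{lemma}\label{injective}
If $K$ is semistable, every nonzero $\phi\in K^\perp\subset A^\vee\otimes B^\vee$ defines an injective map $A\to B^\vee$.
\end{lemma}

\proof Suppose that $\phi(e,\cdot)=0$ for some nonzero $e\in A$. Then $B'=\{\psi(e,\cdot),\ \psi\in K^\perp\}$ has dimension at most $s-1$. Give weight one to $e^\perp\subset A^\vee$ and $B'\subset B^\vee$, and weight zero to the other vectors. All the elements of $K^\perp$ have weight at least one, whereas the mean of $A^\vee\otimes B^\vee$ is at most $\frac{a-1}{a}+\frac{s-1}{b}<1$. This contradicts (\ref{HM}). \qed

\subsection*{The manifolds $X_K$}
Choose integers $r>a+b+s$ and $n>2br$. Let $\cU$ be the tautological bundle on $W=G(r,n)$, and
$$Y=\PP(A\otimes\cU)\times_W\PP(\cU^\vee\otimes B).$$
Over a point $U\simeq\CC^r$ of $W$, a point of $Y$ is represented by nonzero matrices $x,z$ of sizes $a\times r$ and $r\times b$, with product $xz\in A\otimes B$. We define
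$$X_K=\{(U,[x],[z])\in Y,\quad xz\in K\}.$$
From now on $K$ is semistable. Denote by $\pi:X_K\to W$ the projection, by $\xi,\eta$ the two relative hyperplane classes, and by $h$ the Pl\"ucker class. Let
$$\alpha=ar-s,\qquad \beta=br-s,\qquad \gamma=n+b-a,$$
so that $0<\alpha<\beta<\gamma-\beta$.

\begin{prop}\label{fano}
$X_K$ is a smooth Fano manifold of Picard number three. Its nef cone is generated by $\xi$, $\eta+h$ and $h$, and
$$c_1(X_K)=\alpha\xi+\beta(\eta+h)+(\gamma-\beta)h.$$
\end{prop}

\proof By Lemma \ref{injective}, the $s$ equations of $X_K$ are independent linear forms in $z$ as soon as $x\ne0$. So $X_K$ is a projective bundle over $\PP(A\otimes\cU)$, and $c_1(X_K)$ is given by adjunction. The three classes are globally generated and form a basis of the Picard group. It remains to represent the dual basis by curves, which we find in the locus $xz=0$. Two of them are lines in a fiber of $\pi$, along which only $x$ or only $z$ moves. For the third, take a line in $W$, on which $\cU=\cO^{r-1}\oplus\cO(-1)$. Choose $x$ constant in $A\otimes\cO^{r-1}$, and $[z]$ constant in $\PP((\cO^{r-1})^\perp\otimes B)$. On this curve $(\xi,\eta,h)$ has degrees $(0,-1,1)$. \qed

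\medskip
Let $F$ be the fiber of $\pi$ over $U$, and $R$ the bigraded coordinate ring of the cone $C=\{(x,z),\ xz\in K\}$. This cone is a complete intersection. Outside the loci $x=0$ and $z=0$, which have codimension at least two, it is a $(\CC^*)^2$-bundle over $F$. Hence $R$ is a normal domain and $R_{p,q}=H^0(F,\cO(p,q))$.

\subsection*{Isomorphisms and deformations}
The group $\Gamma=PGL_n\times PGL(A)\times PGL(B)$ acts on $Y$. It also acts on $\GG$, the first factor acting trivially.

\begin{prop}\label{complete}
(i) Any isomorphism $X_K\simeq X_{K'}$ is induced by a unique element of $\Gamma$ sending $K$ to $K'$.

(ii) The Kodaira--Spencer map $T_K\GG\to H^1(X_K,T_{X_K})$ is surjective, and its kernel is the tangent space to the orbit of $K$.
\end{prop}

\proof (i) The three coefficients of $c_1$ in Proposition \ref{fano} are distinct, so an isomorphism preserves $\xi,\eta,h$. It induces an automorphism of $W$, which belongs to $PGL_n$ since $n\ne 2r$, and which we may assume to be the identity. We then get automorphisms of $\pi_*\cO(\xi)=A^\vee\otimes\cU^\vee$ and $\pi_*\cO(\eta)=\cU\otimes B^\vee$. Since $\cU$ is simple, they come from $GL(A)$ and $GL(B)$. Finally, $K^\perp$ is the space of sections in $H^0(Y,\cO(\xi+\eta))=A^\vee\otimes B^\vee$ that vanish on $X_K$.

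(ii) Nef line bundles on the Fano manifold $F$ have no higher cohomology. By the Euler and normal exact sequences, the cohomology of $T_F$ is therefore computed by the complex
$$\CC^2\longrightarrow \End(A\otimes U)\oplus\End(U^\vee\otimes B)\longrightarrow (A\otimes B/K)\otimes R_{1,1},$$
placed in degrees $-1,0,1$. Here $R_{1,1}=K^\vee\oplus (A^\vee\otimes B^\vee\otimes\fsl(U))$. The only irreducible $GL(U)$-modules that occur are $\CC$ and $\fsl(U)$, and $\fsl(\cU)$ is acyclic on $W$ by Bott's theorem. The Leray spectral sequence gives
$$H^1(X_K,T_{X_K/W})=\mathrm{Coker}\big(\fgl(A)\oplus\fgl(B)\to\Hom(K,A\otimes B/K)\big).$$
This is also $H^1(X_K,T_{X_K})$, because $H^1(\pi^*T_W)=0$ and $H^0(\pi^*T_W)=\fsl_n$ lifts to $X_K$. \qed

\section{Valuations and Wronskians}

In this section $v$ is a divisorial valuation on a function field $\FF$ over $\CC$. The valuation of a vector or a matrix is the minimum of the valuations of its entries.

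We first recall some standard facts. Call a family of elements of $\FF$ {\it adapted} if their initial forms are algebraically independent in $\gr\FF$. By Abhyankar's inequality, every subfield containing $\CC$ has an adapted transcendence basis, which can be extended to one of any larger subfield. If $t_1,\ldots,t_d$ is such a basis for $\FF$, the forms $d\log t_i$ are a basis of the module generated over the valuation ring by all the $d\log f$. Hence the commuting derivations $\partial_i=t_i\,\partial/\partial t_i$ satisfy
$$v(\partial_if)\ge v(f).$$
Define the valuation of a differential form as that of its coefficients with respect to the $d\log t_i$. It does not depend on the adapted basis, and can be computed in any subfield over which the form is defined. We have $v(df)\ge v(f)$ and $v(\omega\wedge\omega')\ge v(\omega)+v(\omega')$. If $\Omega$ generates the canonical bundle of a smooth model at the center of $v$, then $v(\Omega)$ is the log discrepancy of $v$.

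Suppose that the coordinates $e_1,\ldots,e_p$ on a vector space $P$ of dimension $p\ge2$ are algebraically independent elements of $\FF$. The form
$$\omega_P=e_1^p\,d(e_2/e_1)\wedge\cdots\wedge d(e_p/e_1)$$
is independent of the coordinates, up to a constant. Choosing coordinates that split the filtration of $P^\vee$, we get
\begin{equation}\label{linear}
v(\omega_P)\ge p\,\bv(P^\vee).
\end{equation}

\begin{lemma}\label{wronski}
Let $P_1,\ldots,P_j$ be vector spaces of dimensions $p_i\ge 2$ whose coordinates, taken together, are algebraically independent in $\FF$. Let $c_0=0$ and $c_i=v(\omega_{P_1}\wedge\cdots\wedge\omega_{P_i})$. Given $\rho\in GL_e(\FF)$, let $M$ be the space of row vectors of length $e$ with entries in $\CC[P_1]_{l_1}\otimes\cdots\otimes\CC[P_j]_{l_j}$, filtered by $f\mapsto v(f\rho)$. Then
$$\bv(M)\le\sum_{i=1}^j\frac{l_i}{p_i}(c_i-c_{i-1})+\frac1e\,v(\det\rho).$$
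\end{lemma}

\proof Choose a coordinate $e_i$ on $P_i$, and let $u^{(i)}$ be the corresponding $p_i-1$ affine coordinates. Construct an adapted basis of $\FF$ by extending successively to $\CC(u^{(1)})$, $\CC(u^{(1)},u^{(2)})$, and so on. The group $\partial^{(i)}$ of derivations introduced at the $i$-th step kills $u^{(i')}$ for $i'<i$. So if $J_i=\det(\partial^{(i)}u^{(i)})$, we have
\begin{equation}\label{jacobian}
c_i-c_{i-1}=p_i\,v(e_i)+v(J_i).
\end{equation}

Consider one step, and drop the index $i$. Let $g$ run over the $N$ monomials of degree at most $l$ in $u$, and $\partial^\nu$ over the $N$ monomials of degree at most $l$ in the derivations. By the chain rule, the matrix expressing the $\partial^\nu$ in terms of ordinary partial derivatives in $u$ is block triangular. Its diagonal blocks are the symmetric powers of the Jacobian matrix. The average degree of our monomials being $l(p-1)/p$, the Wronskian $\det(\partial^\nu g)$ is a nonzero constant times $J^{Nl/p}$.

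For $\rho'\in GL_{e'}(\FF)$, Leibniz's rule writes the square matrix $(\partial^\nu(g\rho'))$ as the product of $(\partial^\nu g)\otimes I_{e'}$ and a block triangular matrix with diagonal blocks $\rho'$. Hence
$$\frac1{Ne'}\,v\big(\det(\partial^\nu(g\rho'))\big)=\frac lp\,v(J)+\frac1{e'}\,v(\det\rho').$$

Now take any basis of $M$. To each of its elements $f$, associate the row formed by all the derivatives of $f\rho/\prod e_i^{l_i}$ having order at most $l_i$ in $\partial^{(i)}$ for every $i$. This row has valuation at least $v(f\rho)-\sum l_iv(e_i)$. The rows form a square matrix. Applying the previous formula for $i=j,\ldots,1$, we see that the valuation of its determinant, divided by its size, is $\sum\frac{l_i}{p_i}v(J_i)+\frac1ev(\det\rho)$. We conclude by (\ref{jacobian}). \qed

\medskip
The next lemma controls the failure of an invariant valuation to be monomial. The argument is close to the saturation of lattices of G\'erard and Levelt \cite{gl}. Let $y\in A\otimes\CC^a$ and $y'\in\CC^b\otimes B$ be square matrices whose entries are algebraically independent in $\FF$. Write $\omega_y,\omega_{y'}$ for the forms attached to these two spaces of matrices, and let
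\begin{equation}\label{defeps}
w=\frac{v(\det y)}a,\qquad w'=\frac{v(\det y')}b,\qquad \eps=a^2w+b^2w'-v(\omega_y\wedge\omega_{y'}).
\end{equation}
We filter $A^\vee$ and $B^\vee$ by evaluating linear forms on a column of $y$ and on a row of $y'$.

\begin{lemma}\label{saturation}
Suppose that the restriction of $v$ to $\CC(y,y')$ is invariant under the action $(y,y')\mapsto(yg,g'y')$ of $GL_a\times GL_b$. Then $\eps\ge0$, and
$$w\le \bv(A^\vee)+\frac{a-1}2\,\eps,\qquad w'\le \bv(B^\vee)+\frac{b-1}2\,\eps.$$
\end{lemma}

\proof We work in $\CC(y,y')$, with the derivations $\partial_i$ of an adapted basis. By invariance, the $a^2+b^2$ vector fields defined by the standard basis of $\fgl_a\oplus\fgl_b$ do not decrease $v$. So the matrix $T$ expressing them in terms of the $\partial_i$ has $v(T)\ge0$. The volume form $dy\wedge dy'$ takes the value $\pm(\det y)^a(\det y')^b$ on these fields. Since it is the product of $\omega_y\wedge\omega_{y'}$ with two logarithmic differentials,
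$$0\le v(\det T)=a^2w+b^2w'-v(dy\wedge dy')\le\eps.$$
By Cramer's rule $v(T^{-1})\ge-\eps$. Thus $\partial_iy=y\theta_i$ with $v(\theta_i)\ge-\eps$. If $f$ is a column of $y$, it follows by induction that $\partial^\nu f=yc_\nu$, with $v(c_\nu)\ge-|\nu|\eps$.

Choose a basis of $A^\vee$ that splits its filtration. The entries of $f$ then have initial forms that are linearly independent over $\CC$. The $\partial_i$ induce derivations of the fraction field of $\gr\CC(y,y')$, with field of constants $\CC$. By the generalized Wronskian criterion, there are multi-indices $\nu_1,\ldots,\nu_a$ with $|\nu_i|\le i-1$ for which the Wronskian of the initial forms is nonzero. Therefore
$$a\,\bv(A^\vee)=v\big(\det(\partial^{\nu_1}f,\ldots,\partial^{\nu_a}f)\big)\ge v(\det y)-\binom a2\eps.$$
The same argument applies to $y'$. \qed

\section{K-stability}

This section is devoted to the proof of the following result.

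\begin{theorem}\label{kstab}
Fix $a,b,s$ satisfying (\ref{range}). Let $r$ be large enough, and then $n$ large enough. Then $X_K$ is K-semistable for every semistable $K\in\GG$, and K-polystable for every polystable $K$.
\end{theorem}

Let $X$ be a Fano manifold with anticanonical bundle $L$. A prime divisor $E$ over $X$ has a log discrepancy $A_X(E)$, and it filters each $H^0(X,L^m)$ by the order of vanishing. The mean of this filtration, divided by $m$, has a limit $S_X(E)$. We will use the following criterion, in which a connected reductive group acts on $X$.

\begin{itemize}
\item If $A_X(E)\ge S_X(E)$ for every invariant $E$, then $X$ is K-semistable.
\item Suppose moreover that whenever equality holds, the filtration of $\bigoplus_m H^0(X,L^m)$ is the weight filtration of a one-parameter group of automorphisms of $(X,L)$. Then $X$ is K-polystable.
\end{itemize}

The first assertion is \cite[Theorem 1.2]{zhuang}. The second follows from \cite[Theorem 1.1]{zhuang}. Indeed, a nontrivial equivariant normal test configuration with zero Futaki invariant is special \cite{lixu}, so it comes from an invariant divisor with $A_X(E)=S_X(E)$ \cite{fujita,li}.

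\subsection{Invariant divisors}
Let $E$ be an $SL_n$-invariant prime divisor over $X=X_K$. Since $W$ is homogeneous, $E$ is induced from a $GL_r$-invariant prime divisor over the fiber $F$. Pulling the latter back to $C$, we get a $GL_r$-invariant divisorial valuation $v$ on the fraction field $\FF$ of $R$. Its center meets the smooth locus of $C$, and its log discrepancy is $A_X(E)$.

Let $y$ be the matrix formed by the first $a$ columns of $x$, and $y'$ the matrix formed by the last $b$ rows of $z$. Write
$$x=y\begin{pmatrix}I&p&p'\end{pmatrix},\qquad z=\begin{pmatrix}q'\\ q\\ I\end{pmatrix}y',\qquad\text{so that}\qquad xz=y(q'+pq+p')y'.$$
Solving for $q'$, we see that $y,y',p,p',q$ and the coordinates of $xz\in K$ are birational coordinates on $C$. Lemma \ref{saturation} applies to $(y,y')$. We keep the notation (\ref{defeps}), and let
$$c=v(\omega_K),\qquad \eps'=v(\omega_y\wedge\omega_{y'}\wedge\omega_K)-v(\omega_y\wedge\omega_{y'})-c\ \ge\ 0.$$

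By invariance, all the columns of $x$ define the same filtration of $A^\vee$, and all the rows of $z$ the same filtration of $B^\vee$. So the filtration of $K^\vee\subset R$ by $v$ dominates the quotient filtration. By (\ref{linear}) and (\ref{HM}),
\begin{equation}\label{delta}
\delta:=\frac c\kappa-\bv(A^\vee)-\bv(B^\vee)\ \ge\ 0.
\end{equation}

\begin{lemma}\label{discrepancy}
$A_X(E)\ge c+(\alpha-\kappa)w+(\beta-\kappa)w'-\eps+\eps'$.
\end{lemma}

\proof The canonical bundle of $C$ is generated by the residue $\Omega$ of $dx\wedge dz$. The substitutions for $x$ and $z$ have Jacobians $(\det y)^{r-a}$ and $(\det y')^{r-b}$, and the map $q'\mapsto xz$ has Jacobian $(\det y)^b(\det y')^a$. So up to a constant,
$$\Omega=(\det y\,\det y')^{r-a-b}\,dy\wedge dy'\wedge\mathrm{vol}_K\wedge dp\wedge dp'\wedge dq,$$
where $\mathrm{vol}_K$ is a constant volume form on $K$. The entries of $p,p',q$ are ratios of maximal minors of $x$ or of $z$. They have valuation zero by invariance. Hence
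$$v(\Omega)\ge(r-a-b)(aw+bw')+v(\omega_y\wedge\omega_{y'}\wedge\omega_K).$$
This is the claim, since $a(r-b)=\alpha-\kappa$ and $b(r-a)=\beta-\kappa$. \qed

\subsection{The anticanonical ring}
Since $r\ge a+b$, classical invariant theory \cite{kv,howe} gives a decomposition
$$\CC[x,z]=\CC[A\otimes B]\otimes\bigoplus_{\lambda,\mu}S_\lambda A^\vee\otimes S_\mu B^\vee\otimes V_{\lambda\mu}.$$
The first factor consists of the polynomials in $xz$, and the second of the harmonic polynomials. The partitions $\lambda,\mu$ have at most $a$ and $b$ parts, and $V_{\lambda\mu}$ is the irreducible $GL(U^\vee)$-module of highest weight $(\lambda_1,\ldots,\lambda_a,0,\ldots,0,-\mu_b,\ldots,-\mu_1)$. Its highest weight vectors are polynomials in $y,y'$ alone. We deduce that
$$R=\bigoplus_{\lambda,\mu,k}M_{\lambda\mu k}\otimes V_{\lambda\mu},\qquad M_{\lambda\mu k}=\CC[K]_k\otimes S_\lambda A^\vee\otimes S_\mu B^\vee.$$

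For $f\in M_{\lambda\mu k}$, the valuation is constant on the nonzero elements of the irreducible module $f\otimes V_{\lambda\mu}$. This defines a filtration of $M_{\lambda\mu k}$. To make it explicit, consider the square matrix $\rho=S_\lambda(y)\otimes S_\mu({}^ty')$, of size $e_{\lambda\mu}=\dim(S_\lambda A\otimes S_\mu B)$. View $f$ as a row vector with entries in $\CC[K]_k$. The entries of $f\rho$ span the $GL_a\times GL_b$-module generated by the highest weight vector of $f\otimes V_{\lambda\mu}$. So our filtration is $f\mapsto v(f\rho)$.

We have $v(\det\rho)=e_{\lambda\mu}(|\lambda|w+|\mu|w')$. Lemma \ref{wronski}, applied to the single space $K$, yields
\begin{equation}\label{defect}
D(\lambda,\mu,k):=\frac k\kappa\,c+|\lambda|w+|\mu|w'-\bv(M_{\lambda\mu k})\ \ge\ 0.
\end{equation}
Adding a column of height $a$ to $\lambda$ multiplies $\rho$ by $\det y$, and does not change $D$. The same holds for columns of height $b$ in $\mu$.

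By the Borel--Weil theorem on $W$,
$$H^0(X,L^m)=\bigoplus_{(\lambda,\mu,k)\in\Lambda_m}M_{\lambda\mu k}\otimes\widetilde V_{\lambda\mu},$$
where $\Lambda_m$ is the set of triples with $|\lambda|=m\alpha-k$ and $|\mu|=m\beta-k$. Here $\widetilde V_{\lambda\mu}$ is irreducible under $SL_n$. Its highest weight is obtained from that of $V_{\lambda\mu}$ by adding $m\gamma$ to each entry and appending $n-r$ zeros. Vanishing to a given order along $E$ can be checked on the fibers of $\pi$, so the filtration of $H^0(X,L^m)$ is induced by those of the $M_{\lambda\mu k}$.

Let $\EE_m$ be the expectation for the probability on $\Lambda_m$ proportional to $\dim(M_{\lambda\mu k}\otimes\widetilde V_{\lambda\mu})$, and let $\bar k=\lim\EE_m(k)/m$. Then
$$S_X(E)=\frac{\bar k}\kappa\,c+(\alpha-\bar k)w+(\beta-\bar k)w'-\lim_{m\to\infty}\frac{\EE_m(D)}m.$$
Together with Lemma \ref{discrepancy}, this gives
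\begin{equation}\label{first}
A_X(E)-S_X(E)\ge(\kappa-\bar k)\Big(\frac c\kappa-w-w'\Big)-\eps+\eps'+\lim_{m\to\infty}\frac{\EE_m(D)}m.
\end{equation}

\subsection{A lower bound for the defect}
We first average $D$ against another probability, for which Lemma \ref{wronski} can be used a second time. Assume that $\alpha-1\ge a^2\sqrt r$ and $\beta-1\ge b^2\sqrt r$. For $0\le k\le m$, let $l$ and $l'$ be the largest integers such that
$$l\le a^2m\sqrt r,\quad l\equiv m\alpha-k \bmod a,\qquad l'\le b^2m\sqrt r,\quad l'\equiv m\beta-k\bmod b.$$
Let $\Lambda'_m\subset\Lambda_m$ be the set of triples such that $k\le m$, and $\lambda,\mu$ are obtained from partitions of $l,l'$ by adding columns of heights $a,b$. Let $\EE'_m$ be the expectation for the probability on $\Lambda'_m$ proportional to $e_{\lambda\mu}^2\dim\CC[K]_k$.

\begin{lemma}\label{gain}
As $m\to\infty$, we have $\EE'_m(D)\ge m(\sqrt r\,\eps-\eps')+O(1)$.
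\end{lemma}

\proof Fix $k\le m$. Removing the added columns changes neither $D$ nor $e_{\lambda\mu}$, so we may let $\lambda,\mu$ run over the partitions of $l,l'$. By Cauchy's formula,
$$N=\CC[y]_l\otimes\CC[y']_{l'}\otimes\CC[K]_k\subset R$$
is the direct sum of the filtered spaces $M_{\lambda\mu k}$, each taken $e_{\lambda\mu}$ times. The average of the $\bv(M_{\lambda\mu k})$ with weights $e_{\lambda\mu}^2$ is thus at most $\bv(N)$. Apply Lemma \ref{wronski} to the three factors of $N$, in this order, with $\rho=1$. Since $l/a^2$ and $l'/b^2$ are both $m\sqrt r+O(1)$, we get
$$\bv(N)\le m\sqrt r\;v(\omega_y\wedge\omega_{y'})+\frac k\kappa(c+\eps')+O(1).$$
On the other hand $lw+l'w'=m\sqrt r(a^2w+b^2w')+O(1)$. So the average of $D$ is at least $m\sqrt r\,\eps-\frac k\kappa\eps'+O(1)$, uniformly in $k\le m$. \qed

\medskip
It remains to compare the two probabilities. This involves neither $K$ nor $E$.

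\begin{lemma}\label{compare}
There is a constant $\theta\in(0,1]$, depending only on $a,b,s$, with the following property. For $r$ large enough and then $n$ large enough, we have $\bar k<\kappa$, and for all large $m$ we have $\EE_m\ge\theta\,\EE'_m$ on nonnegative functions.
\end{lemma}

\proof Introduce coordinates $(t,\sigma,\tau)$ by
$$\frac km=t,\qquad \frac{\lambda_i}m=\frac{\alpha-t}a+\sqrt r\,\sigma_i,\qquad \frac{\mu_j}m=\frac{\beta-t}b+\sqrt r\,\tau_j.$$
They belong to the convex cone defined by $t\ge0$ and by $\sigma,\tau$ being nonincreasing with sum zero. On this cone consider the measure $d\nu=t^{\kappa-1}\Delta(\sigma)^2\Delta(\tau)^2\,dt\,d\sigma\,d\tau$, where $\Delta$ is the Vandermonde product. By Weyl's dimension formula, $\nu$ is the limit of the suitably normalized weights $e_{\lambda\mu}^2\dim\CC[K]_k$ as $m\to\infty$. The sets $\Lambda'_m$ fill out the compact region
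$$\Lambda'=\{t\le1,\ \sigma_a\ge-a,\ \tau_b\ge-b\},$$
which does not depend on $r$ or $n$.

By Weyl's formula again, the ratio $\dim\widetilde V_{\lambda\mu}/e_{\lambda\mu}$, suitably normalized, converges uniformly to $\Psi_r\Phi_{r,n}$, where
$$\Psi_r=\prod_i\Big(\frac{\lambda_i}{mr}\Big)^{r-a-b}\prod_j\Big(\frac{\mu_j}{mr}\Big)^{r-a-b}\prod_{i,j}\frac{\lambda_i+\mu_j}{2mr},$$
$$\Phi_{r,n}=\exp(\beta-\alpha)\prod_i\Big(1+\frac{\lambda_i}{m\gamma}\Big)^{n-r}\prod_j\Big(1-\frac{\mu_j}{m\gamma}\Big)^{n-r}.$$
These are functions of $(t,\sigma,\tau)$ on the polytope $\lambda_a,\mu_b\ge0$, and we extend $\Psi_r$ by zero. For fixed $r$, the factor $\Phi_{r,n}$ tends uniformly to $1$ as $n\to\infty$, because $|\lambda|-|\mu|=m(\alpha-\beta)$.

Now $\lambda_i/mr=1+\sigma_i/\sqrt r-(s+t)/ar$, and similarly for $\mu_j$. So as $r\to\infty$, the function $\Psi_r$ converges locally uniformly to
$$\Psi=\exp\Big(-2s-2t-\frac{|\sigma|^2+|\tau|^2}2\Big).$$
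Each $\Psi_r$ is log-concave. Comparing its values at the origin and on a fixed large sphere, we get an exponentially decreasing upper bound, uniform for large $r$. Dominated convergence therefore applies.

For the probability proportional to $\Psi\,d\nu$, the mean of $t$ is $\kappa/2$. This proves the first claim. For the second, the ratio of our two probabilities on $\Lambda'_m$ is uniformly close to $\nu(\Lambda')\Psi/\int\Psi\,d\nu$, which has a positive minimum on $\Lambda'$. \qed

\subsection{Conclusion}

\proof[Proof of Theorem \ref{kstab}]
Since $D\ge0$, Lemmas \ref{gain} and \ref{compare} show that the last term in (\ref{first}) is at least $\theta(\sqrt r\,\eps-\eps')$. We have $\eps'\ge0$, $\theta\le 1$ and $0<\kappa-\bar k\le\kappa$. Bounding $w$ and $w'$ by Lemma \ref{saturation}, we obtain
$$A_X(E)-S_X(E)\ \ge\ (\kappa-\bar k)\,\delta+\Big(\theta\sqrt r-1-\frac{\kappa(a+b)}2\Big)\eps.$$
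Take $r$ so large that the coefficient of $\eps$ is positive. Since $\delta\ge0$ and $\eps\ge0$, the manifold $X_K$ is K-semistable.

Suppose that $K$ is polystable and $A_X(E)=S_X(E)$. Then $\delta=\eps=0$. In particular equality holds in (\ref{HM}), so the filtrations of $A^\vee$ and $B^\vee$ are split by a one-parameter subgroup of $GL(A)\times GL(B)$ preserving $K$. This subgroup acts on $(X,L)$ and on $R$. Let $v_0$ be its weight filtration on $R$. We have $v\ge v_0$, since the two agree on homogeneous generators. Moreover $w\le\bv(A^\vee)$ and $w'\le\bv(B^\vee)$ by Lemma \ref{saturation}, so (\ref{defect}) and (\ref{delta}) give
$$\bv(M_{\lambda\mu k})\le (k+|\lambda|)\,\bv(A^\vee)+(k+|\mu|)\,\bv(B^\vee)=\bv_0(M_{\lambda\mu k}).$$
Hence $v=v_0$ on every $M_{\lambda\mu k}$. The filtration of the anticanonical ring defined by $E$ is the weight filtration of our subgroup, and $X_K$ is K-polystable. \qed

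\section{The moduli space}

Let $\mathfrak M$ be the stack of K-semistable Fano varieties with the dimension and degree of $X_K$. It has a projective good moduli space $\mathbf M$, and its closed points are the K-polystable varieties \cite{lxz,xu}. We choose $r$ and $n$ as in Theorem \ref{kstab}, and assume that the semistable locus $\GG^{ss}$ is not empty.

\begin{theorem}\label{moduli}
The family of the manifolds $X_K$ identifies $[\GG^{ss}/\Gamma]$ with a connected component of $\mathfrak M$, and $Q(s,a,b)=\GG\git SL(A)\times SL(B)$ with a connected component of $\mathbf M$.
\end{theorem}

\proof Theorem \ref{kstab} gives a morphism $[\GG^{ss}/\Gamma]\to\mathfrak M$. By Proposition \ref{complete}(i), it is injective on isomorphism classes and preserves automorphism groups. Fano manifolds are unobstructed, so it is \'etale by Proposition \ref{complete}(ii). It is therefore an open immersion.

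Let $X'$ be a point of $\mathfrak M$ with the same image in $\mathbf M$ as some $X_K$. Let $K_0$ be a polystable point in the orbit closure of $K$. Then $X_{K_0}$ is K-polystable, so it is the unique closed point over this image, and $X'$ specializes to it. By openness, $X'$ belongs to our substack.

The substack is thus saturated, and its good moduli space is an open subscheme of $\mathbf M$ \cite{alper}. This good moduli space is $Q(s,a,b)$, which is projective and irreducible. So it is a connected component. \qed

\medskip
To deduce the first Theorem of the Introduction we use castling transforms \cite{sk}. Taking first the invariants of $SL_{d_3}$, we see that $Q(d_1,d_2,d_3)$ is the quotient of $G(d_3,\CC^{d_1}\otimes\CC^{d_2})$ by $SL_{d_1}\times SL_{d_2}$. Duality of Grassmannians gives
$$Q(d_1,d_2,d_3)\simeq Q(d_1,d_2,d_1d_2-d_3)\qquad\text{for } 0<d_3<d_1d_2.$$
Suppose that $Q(d_1,d_2,d_3)$ has positive dimension. Then each $d_i\ge2$, and the format is not $(2,2,2)$. If the format is $(d,d,d)$, we replace it by $(d,d,d^2-d)$. So we may assume that the three integers are not all equal, and name them $s,a,a'$ with $a'<a$. Then $b=sa-a'$ satisfies (\ref{range}), and our moduli space is $Q(s,a,b)$. Theorem \ref{moduli} and Proposition \ref{fano} complete the proof.

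For instance, the component $\PP^1$ is obtained for $(s,a,b)=(4,4,14)$, and the component $\PP(6,9,12)$ for $(s,a,b)=(3,6,15)$.

\begin{coro}\label{consequences}
Suppose that $Q(s,a,b)$ has positive dimension.

(i) The manifolds $X_K$ with $K$ polystable are K\"ahler--Einstein, and any Gromov--Hausdorff limit of these manifolds, with Einstein constant one, is again one of them.

(ii) There is a non-isotrivial smooth family of K-semistable Fano manifolds over $\PP^1$.
\end{coro}

\proof (i) The metrics exist by \cite{cds,tian}. By \cite{lwx,odaka}, a Gromov--Hausdorff limit is a K-polystable variety in the closure of our component, hence in the component itself.

(ii) The homogeneous coordinate ring of $\GG$ is factorial and $SL(A)\times SL(B)$ is connected and semisimple, so the irreducible factors of an invariant are invariant. As the quotient has positive dimension, there are two non-proportional irreducible homogeneous invariants. The unstable locus therefore has codimension at least two, and a general line in $\GG$ avoids it. This line is not contracted in $Q(s,a,b)$, since an ample bundle on the quotient pulls back to a positive power of the Pl\"ucker bundle. \qed

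\end{document}
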